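\documentclass[11pt, letterpaper, leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\N}{\mathbb{N}_0}
\newcommand{\ring}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sec}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jet}{\mathscr{J}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\void}{\varnothing}
\newcommand{\init}{\operatorname{in}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\|#1\|}
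\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}

\title{$C^\infty(\mathbb{R}^n)$ Extension and Nonnegative Extension\\ by Transfinite Refinement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve Whitney's extension problem for $C^\infty(\Rn)$ on arbitrary closed sets, together with its nonnegative and convex selection versions. A solution exists exactly when a transfinitely iterated Glaeser refinement has no empty fiber. For scalar functions and $n\ge2$, the number of refinements needed is exactly the ordinal $\omega^{n-1}$.
\end{abstract}

\section{Introduction}

Let $n$ and $D$ be positive integers. By $C^\infty(\Rn,\R^D)$ we mean the infinitely differentiable maps $\Rn\to\R^D$, with no restriction on growth. Let $\ring:=\R[[z_1,\dots,z_n]]$ be the ring of formal power series, and give $\F:=\ring^D$ the topology of convergence of each coefficient. For $P\in\F$, let $\pi_mP$ be the sum of the terms of degree at most $m$. The Taylor series of $F$ at $x$ is
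\begin{equation*}
\jet_xF:=\sum_\alpha\frac{\partial^\alpha F(x)}{\alpha!}z^\alpha\in\F.
\end{equation*}
As usual, $\omega$ is the first infinite ordinal. We study the following problem.

\begin{problem}\label{prob.main}
Let $E\subset\Rn$ be closed. For each $x\in E$, let $K(x)\subset\R^D$ be closed and convex. Decide whether there exists $F\in C^\infty(\Rn,\R^D)$ with $F(x)\in K(x)$ for all $x\in E$.
\end{problem}

We call such an $F$ a \underline{solution}. No regularity of $x\mapsto K(x)$ is assumed. There are three principal cases.
\begin{itemize}
\item \underline{Whitney's problem}: does $f:E\to\R$ extend to a $C^\infty$ function? Here $K(x)=\set{f(x)}$.
\item The \underline{nonnegative problem}: does $f:E_0\to[0,\infty)$ extend to a $C^\infty$ function that is nonnegative on $\Rn$? Here $E=\Rn$, with $K(x)=\set{f(x)}$ on $E_0$ and $K(x)=[0,\infty)$ elsewhere.
\item Does a system of linear equations and inequalities $\sum_jA_{ij}(x)F_j(x)\le b_i(x)$, with arbitrary functions as coefficients, have a $C^\infty$ solution?
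\end{itemize}

Our answer is obtained by repeatedly discarding series that cannot be Taylor series of a solution.

\begin{definition}\label{def.ref}
Let $H=(H_x)_{x\in E}$ be a family of subsets of $\F$, let $x_0\in E$, and let $P_0\in H_{x_0}$. We say that $P_0$ \underline{passes the test of order $m$} if for every $k\ge1$ and $\eps>0$ there is $\delta>0$ with the following property. For any distinct $x_1,\dots,x_k\in E$ with $0<\abs{x_i-x_0}<\delta$, there exist $P_i\in H_{x_i}$ such that the polynomials $T_i(y):=(\pi_mP_i)(y-x_i)$, $0\le i\le k$, satisfy
\begin{equation}\label{eq.test}
\abs{\partial^\alpha(T_i-T_j)(x_i)}\le\eps\abs{x_i-x_j}^{m-\abs{\alpha}}\quad\text{for }\abs{\alpha}\le m,\ i\ne j.
\end{equation}
We say that $P_0$ is \underline{$H$-admissible} at $x_0$ if it passes the tests of all orders. The \underline{refinement} $H'$ of $H$ is defined by letting $H'_x$ be the closure of the set of $H$-admissible series at $x$.
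\end{definition}

Given the data of Problem \ref{prob.main}, we define $H^\mu$ for every ordinal $\mu$ by
\begin{equation*}
H^0_x:=\set{P\in\F:P(0)\in K(x)},\qquad H^{\mu+1}:=(H^\mu)',\qquad H^\mu_x:=\bigcap_{\nu<\mu}H^\nu_x\ \text{ for limit }\mu.
\end{equation*}

\begin{theorem}\label{thm.main}
Let $\lambda:=\omega^{n-1}\cdot D$ if $n\ge2$, and $\lambda:=3D+1$ if $n=1$.
\begin{enumerate}[(A)]
\item Problem \ref{prob.main} has a solution if and only if $H^\lambda_x\ne\void$ for every $x\in E$.
\item In that case, $H^\lambda_x$ is the closure of $\set{\jet_xF:F\text{ is a solution}}$ for every $x\in E$. If all the sets $K(x)$ are affine subspaces, there is no need to take the closure.
\end{enumerate}
\end{theorem}

One consequence can be stated without any reference to power series. It is a substitute in $C^\infty$ for the finiteness principle.

\begin{theorem}\label{thm.count}
Problem \ref{prob.main} has a solution if and only if its restriction to each countable compact subset of $E$ has one. In particular, a function has a nonnegative $C^\infty$ extension if each of its restrictions to a countable compact set has one.
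\end{theorem}

For $n\ge2$, the length of the iteration cannot be reduced. Nor is the infinite length an artifact of Definition \ref{def.ref}: by part (B) below, no criterion built from finitely many nested countable unions and intersections of open or closed conditions can decide Whitney's problem.

\begin{theorem}\label{thm.sharp}
Let $n\ge2$.
\begin{enumerate}[(A)]
\item For each $\mu<\omega^{n-1}\cdot D$, there is an instance of Problem \ref{prob.main} that has no solution, although $H^\mu_x\ne\void$ for every $x\in E$. For $D=1$, there are such instances both of Whitney's problem and of the nonnegative problem.
\item In the space of nonempty compact subsets of $\R^{n+1}$ with the Hausdorff metric, the sets contained in the graph of a $C^\infty$ function $\Rn\to\R$ do not form a Borel set of finite class.
\end{enumerate}
\end{theorem}

We now place these results among earlier ones. Whitney \cite{W34} solved the extension problem for $C^m(\R)$ with $m$ finite. Glaeser \cite{G58} treated $C^1(\Rn)$, and Fefferman \cite{F06} treated $C^m(\Rn)$, following work of Bierstone, Milman, and Paw{\l}ucki \cite{BMP03}. The test \eqref{eq.test} for a fixed $m$ is taken from \cite{F06}. Systems of equations were handled by Fefferman and Luli \cite{FL14}. For nonnegative interpolation on finite sets, Fefferman, Israel, and Luli \cite{FIL16,FIL17} proved a finiteness principle, and Jiang and Luli \cite{JL20} constructed $C^2(\R^2)$ extension operators of bounded depth; see also \cite{FJL}. The work closest to ours is that of Jiang, Luli, and O'Neill \cite{JLO-inf}, who solved the nonnegative and selection problems on infinite sets for finite $m$. For finite $m$, a finite number of refinements suffices.

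The case $m=\infty$ does not follow by applying these theorems for every $m$. On the line, a function that has a $C^m$ extension for every $m$ has a $C^\infty$ extension, by a theorem of Merrien \cite{Mer66}. Paw{\l}ucki \cite{P98} showed that this is false in the plane. (We also recall examples of this kind due to C.~Fefferman and F.~Jiang, including one for nonnegative extension, for which we do not have a precise reference.) Bierstone and Milman \cite{BM98} characterized the closed subanalytic sets on which it is true. We know of no earlier criterion for $C^\infty$ extension from arbitrary closed sets when $n\ge2$, with or without the sign constraint.

The proof of Theorem \ref{thm.main} has two independent halves, which we outline here.

First, we show that the refinement stops. For finite $m$ this is proved by induction on the dimension of the fibers \cite{G58,BMP03,F06,JLO-inf}. Our fibers have infinite dimension, but the differences of elements of a fiber span a submodule of $\F$. We induct on its Hilbert--Samuel polynomial, which we regard as an ordinal at most $\omega^n\cdot D$. The main point is that this ordinal is upper semicontinuous in a strong form: the fibers near $x$ are controlled by the tangent cone at $x$ \emph{away from its vertex}. There the cone is a product with a line, and this saves one power of $\omega$.

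Second, we show that a family with nonempty fibers that equals its own refinement has a $C^\infty$ section. The finiteness principle of \cite{FIL16,JLO-sf} gives $C^m$ sections for each $m$. A convex version of Whitney's spectral theorem \cite{W48} lets us approximate $C^m$ sections by $C^{m+1}$ sections, and we pass to the limit in the manner of Mittag-Leffler.

Our argument gives no control on the growth of the derivatives of $F$ with their order. This leaves the following question.

\begin{problem}
Is there an analogue of Theorem \ref{thm.main} for the nonquasianalytic Gevrey classes?
\end{problem}

For a broad account of extension and interpolation problems, see the book \cite{FI20}.

\section{Preliminaries}

We write $B(x,r)$ for the open Euclidean ball, $\e_1,\dots,\e_D$ for the standard basis of $\R^D$, and $\mm$ for the maximal ideal of $\ring$. If $F$ is $C^m$ near $x$, then $\jet^m_xF\in\pi_m\F$ denotes its Taylor polynomial of degree $m$ at $x$, in the variable $z$. Constants $C$ may change from line to line.

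\subsection{Submodules and their ranks}

The ring $\ring$ is Noetherian and local. By Krull's intersection theorem, every submodule $I\subset\F$ satisfies
\begin{equation}\label{eq.krull}
I=\set{g\in\F:\pi_mg\in\pi_mI\text{ for all }m}.
\end{equation}
In particular, $I$ is closed. The \underline{Hilbert--Samuel function} of $I$ is
\begin{equation*}
h_I(m):=\dim\pi_m\F-\dim\pi_mI.
\end{equation*}

Order the monomials $z^\alpha\e_i$ lexicographically by $(\abs{\alpha},i,\alpha_1,\dots,\alpha_n)$. For $g\ne0$, let $\init(g)$ be the least monomial occurring in $g$, and set $\init(I):=\set{\init(g):0\ne g\in I}$. This set is closed under multiplication by each $z_j$, so we may view it as a $D$-tuple of monomial ideals. By Gaussian elimination, $h_I(m)$ is the number of monomials of degree at most $m$ outside $\init(I)$. Hence $h_I(m)$ agrees for large $m$ with a polynomial $p_I(m)$. We order polynomials by their values for large $m$. These invariants are standard, and their semicontinuity plays a central role for subanalytic sets in \cite{BM98}.

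\begin{lemma}\label{lem.alg}
The following hold for submodules of $\F$.
\begin{enumerate}[(A)]
\item Every sequence $(I_j)$ has a subsequence along which $\init(I_j)$ is nonincreasing.
\item If $I'\subset I$, then $p_{I'}\ge p_I$, with equality only if $I'=I$.
\item Given a polynomial $p$, only finitely many sets $\init(I)$ occur with $p_I=p$. Moreover, there is an integer $m_0=m_0(p)$ such that every $I$ with $p_I=p$ satisfies
\begin{equation}\label{eq.m0}
h_I(m_0)=p(m_0)\quad\text{and}\quad\set{g\in I:\pi_{m_0}g=0}\subset\mm I.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Maclagan \cite{Mac01} proved that every infinite family of monomial ideals contains two that are comparable under inclusion. There is also no infinite strictly increasing chain of ideals. Ramsey's theorem, applied to each of the $D$ components in turn, gives (A). Part (B) follows from \eqref{eq.krull}.

If $\init(I')\subsetneq\init(I)$, then $p_{I'}\ge p_I+1$. So (A) implies the first assertion of (C). Choose $m_0$ so large that each of these finitely many sets is generated in degrees at most $m_0$ and has $h_I(m_0)=p(m_0)$. Let $0\ne g\in I$ with $\pi_{m_0}g=0$. Then $\init(g)=z_j\init(g')$ for some $j$ and some $g'\in I$. Subtracting a multiple of $z_jg'$ from $g$ either gives $0$ or raises the initial monomial. By repeating this step, we see that $\pi_mg\in\pi_m(\mm I)$ for all $m$. Thus $g\in\mm I$ by \eqref{eq.krull}.
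\end{proof}

We will use the following classical result of Macaulay and Gotzmann; see Sections 4.2 and 4.3 of \cite{BH98}.

\begin{lemma}\label{lem.mac}
The Hilbert polynomial $q$ of a standard graded algebra over a field can be written as
\begin{equation}\label{eq.mac}
q(m)=\sum_{j=1}^s\binom{m+a_j-j+1}{a_j},\qquad s\ge0,\quad a_1\ge\dots\ge a_s\ge0.
\end{equation}
\end{lemma}

Suppose that exactly $r$ of the $D$ components of $\init(I)$ are zero. Then $p_I(m)=r\binom{m+n}{n}+q(m)$ with $\deg q\le n-1$. Each nonzero component contributes to $q$ the Hilbert polynomial of the quotient of $\R[z_0,\dots,z_n]$ by the same monomials. A sum of Hilbert polynomials is again one, as we see by taking the fiber product of the nonzero algebras over $\R$. So $q$ has the form \eqref{eq.mac} with all $a_j\le n-1$.

\begin{definition}
The \underline{rank} of $I$ is the ordinal $\rho(I):=\omega^n\cdot r+\omega^{a_1}+\dots+\omega^{a_s}$.
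\end{definition}

If two sequences $(a_j)$ first differ at the index $j$, then the difference of the two sums \eqref{eq.mac} is dominated by the one with the larger $a_j$, where a missing term counts as smallest. Hence $\rho(I)$ is determined by $p_I$, and
\begin{equation}\label{eq.order}
\rho(I)<\rho(I')\quad\text{if and only if}\quad p_I<p_{I'}.
\end{equation}
This well-ordering goes back to Sit \cite{S75}; see also \cite{AP04}.

Every rank can be written uniquely as $\omega\xi+c$ with $c$ finite. We have $\xi<\omega^{n-1}\cdot D$ if and only if $I\ne0$. The number $c$ counts the zeros among the $a_j$, so $\xi$ determines $p_I$ up to an additive constant.

We call $I$ \underline{cylindrical} if it is generated by a submodule $I'\subset\R[[z_1,\dots,z_{n-1}]]^D$. In this case, expanding in powers of $z_n$ gives
\begin{equation}\label{eq.cyl}
h_I(m)=\sum_{i=0}^mh_{I'}(i).
\end{equation}

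\begin{lemma}\label{lem.cyl}
For each ordinal $\xi$ there is an integer $c(\xi)\ge0$ such that every cylindrical module of rank $\omega\xi+c$ has $c\le c(\xi)$. If $n=1$, we may take $c(\xi)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq.cyl}, $p_{I'}(m)=p_I(m)-p_I(m-1)$, and this is determined by $\xi$. By Lemma \ref{lem.alg}(C) in $n-1$ variables, there are finitely many possibilities for $h_{I'}$, hence for $p_I$. If $n=1$, then $h_{I'}$ is a constant $r$, and $\rho(I)=\omega r$.
\end{proof}

\subsection{Convex sets of series}

\begin{definition}
A set $G\subset\F$ is \underline{$\ring$-convex} if $\theta P+(1-\theta)Q\in G$ whenever $P,Q\in G$ and $\theta\in\ring$ satisfies $0<\theta(0)<1$. For such a set $G\ne\void$, we write
\begin{equation*}
I(G):=\set{c(P-Q):c\ge0,\ P,Q\in G}.
\end{equation*}
\end{definition}

\begin{lemma}\label{lem.conv}
Let $G\ne\void$ be $\ring$-convex, let $H$ be its closure, and let $I=I(G)$.
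\begin{enumerate}[(A)]
\item $I$ is a submodule, $H$ is $\ring$-convex, and $I(H)=I$.
\item $H+\mm I=H$. Consequently, $\sum_i\theta_iP_i\in H$ for any finitely many $P_i\in H$ and $\theta_i\in\ring$ with $\sum_i\theta_i=1$ and $\theta_i(0)\ge0$.
\item Let $\pi=\pi_{m_0}$ with $m_0=m_0(p_I)$. Let $H^\circ$ be the set of $P\in H$ such that $\pi P$ lies in the relative interior of $\pi H$. Then $H^\circ$ is dense in $H$, and $H^\circ\subset G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G$ is convex, $I$ is a vector space. If $P,Q\in G$ and $0<\theta(0)<1$, then $\theta(P-Q)=(\theta P+(1-\theta)Q)-Q\in I$. Such $\theta$ span $\ring$, so $I$ is a submodule. The rest of (A) holds because $I$ is closed and multiplication is continuous.

For (B), let $P,P_1,P_2\in H$, $\phi\in\mm$, and $0<\eta<1$. Then $H$ contains
\begin{equation*}
(1-\eta)P+\eta\left[\left(\tfrac12+\tfrac{\phi}{\eta}\right)P_1+\left(\tfrac12-\tfrac{\phi}{\eta}\right)P_2\right].
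\end{equation*}
Letting $\eta\to0$, we get $P+\phi(P_1-P_2)\in H$. Iteration gives $H+\mm I=H$. The second assertion follows from $\sum_i\theta_iP_i=\sum_i\theta_i(0)P_i+\sum_i(\theta_i-\theta_i(0))(P_i-P_1)$.

We turn to (C). The set $H^\circ$ is nonempty, and the open segment from a point of $H^\circ$ to a point of $H$ lies in $H^\circ$. So $H^\circ$ is dense. Choose generators $P_i-Q_i$, $1\le i\le\ell$, of $I$, with $P_i,Q_i\in G$, and let $B$ be the average of these $2\ell$ elements of $G$. Let $P\in H^\circ$. The convex set $\pi G$ is dense in $\pi H$, so it contains the relative interior of $\pi H$. Hence, for small $\eta>0$, there is $P^*\in G$ with $\pi P=\pi((1-\eta)P^*+\eta B)$. By \eqref{eq.m0}, there are $\phi_i\in\mm$ such that
\begin{equation*}
P=(1-\eta)P^*+\frac{\eta}{\ell}\sum_{i=1}^\ell\left[\left(\tfrac12+\phi_i\right)P_i+\left(\tfrac12-\phi_i\right)Q_i\right].
\end{equation*}
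The right-hand side belongs to $G$.
\end{proof}

A \underline{bundle} is a family $H=(H_x)_{x\in E}$ of closed $\ring$-convex sets, possibly empty. It is \underline{stable} if $H'=H$. We write $\rho(H_x):=\rho(I(H_x))$, and we regard $\rho(\void)$ as larger than every ordinal.

\begin{remark}\label{rem.test}
We record three simple facts about Definition \ref{def.ref}.
\begin{enumerate}[(a)]
\item Taking $j=0$ in \eqref{eq.test}, we see that $\pi_mP_i\to\pi_mP_0$ as $\eps,\delta\to0$. For $\eps,\delta\le1$, the $\pi_mP_i$ are bounded in terms of $m$, $n$, and $P_0$.
\item Therefore, for $\eps,\delta\le1$, the polynomials $(\pi_{m-1}P_i)(y-x_i)$ satisfy the inequalities \eqref{eq.test} for $\abs{\alpha}\le m-1$, with $\eps$ replaced by a constant $C(m,n,P_0)$. In particular, the test of order $m$ implies the tests of lower order.
\item Suppose $F$ is $C^m$ near $x_0$, with $\jet^m_{x_0}F=\pi_mP_0$ and $\jet^m_yF\in\pi_mH_y$ for all $y\in E$ near $x_0$. Then $P_0$ passes the test of order $m$, by Taylor's theorem.
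\end{enumerate}
\end{remark}

\begin{lemma}\label{lem.bundle}
If $H$ is a bundle, then the set of $H$-admissible series at each point is $\ring$-convex. Consequently, every $H^\mu$ is a bundle.
\end{lemma}

\begin{proof}
Let $P_0,Q_0$ be admissible at $x_0$, and let $0<\theta(0)<1$. Fix $m$ and put $\vartheta(y):=(\pi_m\theta)(y-x_0)$. Then $0<\vartheta<1$ near $x_0$. Given $x_1,\dots,x_k$ near $x_0$, let $P_i$ and $Q_i$ be supplied by the test of order $m$, with polynomials $T_i$ and $\tilde T_i$. The series $(\jet_{x_i}\vartheta)P_i+(1-\jet_{x_i}\vartheta)Q_i$ lies in $H_{x_i}$. The associated polynomial is the Taylor polynomial at $x_i$ of $\vartheta T_i+(1-\vartheta)\tilde T_i$, and the latter has bounded coefficients by Remark \ref{rem.test}(a). The Leibniz rule and Taylor's theorem give \eqref{eq.test} for these series, with $C(\eps+\delta)$ in place of $\eps$. This proves the first assertion. The second follows by induction from Lemma \ref{lem.conv}(A).
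\end{proof}

Transfinite induction also shows that $H^\mu_x$ depends only on the data near $x$. By Remark \ref{rem.test}(c),
\begin{equation}\label{eq.nec}
\text{if $F$ is a solution in a neighborhood of $x\in E$, then $\jet_xF\in H^\mu_x$ for every $\mu$.}
\end{equation}

\subsection{The finiteness principle}

We need the finiteness principle for shape fields. It is due to Fefferman, Israel, and Luli \cite{FIL16} for $D=1$, and it is Theorem 2.4 of \cite{JLO-sf} for general $D$. We state the special case of a shape field $\Gamma(x,M)$ that does not depend on $M$, with $C_w=\delta_{\max}=1$.

\begin{lemma}\label{lem.FP}
There exist $k^\sharp$ and $C$, depending only on $m,n,D$, such that the following holds. Let $Q\subset\Rn$ be a cube of sidelength at most $1$, let $S\subset Q$ be finite, let $x_0\in S$, and let $M>0$. For each $x\in S$, let $\Gamma(x)\subset\pi_m\F$ contain $\pi_m(\theta P_1+(1-\theta)P_2)$ whenever $P_1,P_2\in\Gamma(x)$ and $\theta\in\ring$ satisfies $0\le\theta(0)\le1$.

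Suppose that for each $S'\subset S$ with at most $k^\sharp$ points there are $P_x\in\Gamma(x)$, $x\in S'$, such that the polynomials $T_x:=P_x(\,\cdot-x)$ satisfy
\begin{equation*}
\abs{\partial^\alpha(T_x-T_y)(x)}\le M\abs{x-y}^{m+1-\abs{\alpha}}\quad\text{for }x,y\in S',\ \abs{\alpha}\le m.
\end{equation*}
Then there exist $P\in\Gamma(x_0)$ and $F\in C^{m+1}(Q,\R^D)$ such that $\jet^m_xF\in\Gamma(x)$ for all $x\in S$, and $\abs{\partial^\alpha(F-P(\,\cdot-x_0))}\le CM$ on $Q$ for $\abs{\alpha}\le m+1$.
\end{lemma}

\section{Stabilization of the refinement}

We begin with the semicontinuity of the rank.

\begin{lemma}\label{lem.usc}
Let $H$ be a bundle, and suppose $H'_x$ is nonempty of rank $\omega\xi+c$. Then every $y\in E\setminus\set{x}$ sufficiently close to $x$ satisfies
\begin{equation}\label{eq.usc}
\rho(H_y)\le\omega\xi+\min\set{c,c(\xi)}.
\end{equation}
\end{lemma}

\begin{proof}
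Since an admissible series exists at $x$, the fibers $H_y$ are nonempty near $x$. Suppose that \eqref{eq.usc} fails along a sequence $y_j\to x$, $y_j\ne x$. Write $I:=I(H'_x)$, $I_j:=I(H_{y_j})$, and $r_j:=\abs{y_j-x}$. After passing to a subsequence, we may assume that $(y_j-x)/r_j$ tends to a unit vector $v$. By Lemma \ref{lem.alg}(A), we may also assume that
\begin{equation}\label{eq.mono}
h_{I_1}(m)\le h_{I_2}(m)\le\cdots\quad\text{for every }m.
\end{equation}

Let $J_d:=\set{\pi_dg:g\in I\text{ has no terms of degree}<d}$. Then $J:=\bigoplus_dJ_d$ is a graded submodule of $\R[z]^D$, and $\dim\pi_mI=\sum_{d\le m}\dim J_d$. Define
\begin{equation*}
V_m:=\set{\jet^m_vg:g\in J}\subset\pi_m\F,\qquad h^*(m):=\dim\pi_m\F-\dim V_m.
\end{equation*}

\begin{claim}\label{claim.1}
We have $h_{I_j}(m)\le h^*(m)$ for all $j$ and $m$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim.1}]
Fix $m$. Let $g_d\in J_d$, say $g_d=\pi_dg$ with $g\in I$. By Lemma \ref{lem.conv}(A), $g$ is a multiple of the difference of two admissible series. The test of order $M:=\max\set{m,d}$ with $k=1$ gives $g^j\in I_j$ with
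\begin{equation*}
\partial^\alpha g^j(0)=\partial^\alpha(\pi_Mg)(y_j-x)+o(r_j^{M-\abs{\alpha}})\quad\text{for }\abs{\alpha}\le M.
\end{equation*}
Hence $r_j^{\abs{\alpha}-d}\partial^\alpha g^j(0)\to\partial^\alpha g_d(v)$ for $\abs{\alpha}\le m$. In other words, $r_j^{-d}(\pi_mg^j)(r_jz)\to\jet^m_vg_d$.

It follows that each element of $V_m$ is a limit of elements of the spaces $\set{P(r_jz):P\in\pi_mI_j}$. Applying this to a basis of $V_m$, we get $\dim\pi_mI_j\ge\dim V_m$ for large $j$. This is the desired inequality for large $j$, and \eqref{eq.mono} extends it to all $j$.
\end{proof}

\begin{claim}\label{claim.2}
There is a cylindrical module $I^*$ with $h^*=h_{I^*}\le h_I$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim.2}]
A rotation does not change the dimensions involved, so we may assume that $v=(0,\dots,0,1)$. Since $J$ is a graded $\R[z]$-module, $V_m$ is the module generated by the $m$-jets at $v$ of the homogeneous elements of $J$. Introduce coordinates $(u,s)\in\R^{n-1}\times\R$ near $v$ by $z=(1+s)(u,1)$. An element $g\in J_d$ becomes $(1+s)^dg(u,1)$, and $(1+s)^d$ is a unit. Let $I'\subset\R[[u]]^D$ be generated by all these $g(u,1)$, and let $I^*\subset\R[[u,s]]^D$ be generated by $I'$. The change of coordinates carries $V_m$ onto $\pi_mI^*$, so $h^*=h_{I^*}$.

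The map $g\mapsto g(u,1)$ is a bijection from the homogeneous elements of degree $d$ in $\R[z]^D$ onto the elements of degree at most $d$ in $\R[u]^D$. It carries $J_d$ into $\pi_dI'$. Hence $h_{I'}(d)$ is at most the codimension of $J_d$ among the homogeneous elements of degree $d$. Summing over $d\le m$ and using \eqref{eq.cyl}, we obtain $h_{I^*}(m)\le h_I(m)$.
\end{proof}

By the two claims and \eqref{eq.order}, $\rho(I_j)\le\rho(I^*)\le\omega\xi+c$. Lemma \ref{lem.cyl} then gives $\rho(I^*)\le\omega\xi+c(\xi)$ as well. So $y_j$ satisfies \eqref{eq.usc}, a contradiction.
\end{proof}

We return to the bundles $H^\mu$. Let $G^\mu_x$ be the set of $H^\mu$-admissible series at $x$, so that $H^{\mu+1}_x$ is the closure of $G^\mu_x$. We say that $x$ is \underline{settled at $\mu$} if $H^\nu_x=H^\mu_x$ for all $\nu\ge\mu$. For ordinals $\mu$ and $\rho$, consider the statement
\begin{equation*}
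\mathrm{S}(\mu,\rho):\quad\text{every $x\in E$ with $\rho(H^\mu_x)<\rho$ is settled at $\mu$.}
\end{equation*}
By Lemma \ref{lem.alg}(B), $\rho(H^\mu_x)$ is nondecreasing in $\mu$. Hence $\mathrm{S}(\mu,\rho)$ implies $\mathrm{S}(\mu',\rho)$ for all $\mu'\ge\mu$.

The next lemma shows that each rank costs at most two refinements. Note that a fiber can shrink while its rank stays the same.

\begin{lemma}\label{lem.two}
$\mathrm{S}(\mu,\rho)$ implies $\mathrm{S}(\mu+2,\rho+1)$.
\end{lemma}

\begin{proof}
Suppose $\rho(H^{\mu+2}_x)\le\rho$. If $\rho(H^\mu_x)<\rho$, there is nothing to prove. So we may assume that $H^\mu_x$, $H^{\mu+1}_x$, and $H^{\mu+2}_x$ all have rank $\rho$. By Lemma \ref{lem.usc}, there is an open set $U\ni x$ such that $\rho(H^{\mu+1}_y)\le\rho$ for all $y\in E\cap U$. Let
\begin{equation*}
Z:=\set{y\in E\cap U:\rho(H^\mu_y)=\rho}.
\end{equation*}
Then $x\in Z$, and the points of $(E\cap U)\setminus Z$ are settled at $\mu$. For $y\in Z$, Lemma \ref{lem.alg}(B) gives $I(H^\mu_y)=I(H^{\mu+1}_y)=:I_y$. All these modules have the same polynomial $p$. Put $m_0:=m_0(p)$ and $\pi:=\pi_{m_0}$. By \eqref{eq.m0}, the number $d:=\dim\pi I_y$ is the same for all $y\in Z$.

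Fix $P\in(H^{\mu+2}_x)^\circ$. By Lemma \ref{lem.conv}(C), it suffices to show that $P\in H^\nu_x$ for all $\nu$.

\begin{claim}\label{claim.3}
After shrinking $U$, there exists $\eta>0$ such that for every $y\in Z$,
\begin{equation*}
W_y:=\set{Q\in H^\mu_y:\abs{\pi Q-\pi P}<\eta}\subset H^{\mu+1}_y.
\end{equation*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim.3}]
Otherwise there are $y_j\in Z$ and $Q_j\in H^\mu_{y_j}\setminus H^{\mu+1}_{y_j}$ with $y_j\to x$ and $\pi Q_j\to\pi P$. The set $\pi H^{\mu+2}_x$ has dimension $d$. By Lemma \ref{lem.conv}(C), we can choose $R_0,\dots,R_d\in G^{\mu+1}_x$ such that the $\pi R_i$ are affinely independent and $\pi P$ has positive barycentric coordinates with respect to them. By Remark \ref{rem.test}(a), there are $R_{ij}\in H^{\mu+1}_{y_j}$ with $\pi R_{ij}\to\pi R_i$; if $y_j=x$, we take $R_{ij}=R_i$.

For large $j$, the points $\pi R_{0j},\dots,\pi R_{dj}$ are affinely independent. So their affine hull contains the $d$-dimensional set $\pi H^\mu_{y_j}$. The barycentric coordinates of $\pi Q_j$ converge to those of $\pi P$, and are therefore positive for large $j$. Thus $\pi Q_j=\pi Q'_j$ for some $Q'_j\in H^{\mu+1}_{y_j}$. By \eqref{eq.m0}, $Q_j-Q'_j\in\mm I_{y_j}$. Lemma \ref{lem.conv}(B) now gives $Q_j\in H^{\mu+1}_{y_j}$, a contradiction.
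\end{proof}

We prove by induction on $\nu\ge\mu+1$ that $W_y\subset H^\nu_y$ for all $y\in Z$. Claim \ref{claim.3} is the base case, and limit stages are immediate. Assume the statement for $\nu$. Let $y\in Z$ and $Q\in W_y\cap G^\mu_y$.

Apply to $Q$ the test of order $m\ge m_0$ for the bundle $H^\mu$, with $\eps$ and $\delta$ small. For points $y_1,\dots,y_k\in E\cap U$ near $y$, it supplies $Q_i\in H^\mu_{y_i}$. If $y_i\notin Z$, then $H^\mu_{y_i}=H^\nu_{y_i}$. If $y_i\in Z$, then $Q_i\in W_{y_i}\subset H^\nu_{y_i}$, because $\pi Q_i$ is close to $\pi Q$. Thus $Q$ passes the same test for $H^\nu$. By Remark \ref{rem.test}(b), $Q\in G^\nu_y$.

The set $W_y$ is relatively open in $H^{\mu+1}_y$, so $W_y\cap G^\mu_y$ is dense in $W_y$. Hence $W_y\subset H^{\nu+1}_y$, which completes the induction. Since $P\in W_x$, the lemma follows.
\end{proof}

The second bound in \eqref{eq.usc} lets us pass infinitely many ranks in a single step.

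\begin{lemma}\label{lem.one}
$\mathrm{S}(\mu,\omega\xi+c(\xi)+1)$ implies $\mathrm{S}(\mu+1,\omega(\xi+1))$.
\end{lemma}

\begin{proof}
Suppose $\rho(H^{\mu+1}_x)<\omega(\xi+1)$. By Lemma \ref{lem.usc}, every $y\in E\setminus\set{x}$ near $x$ has $\rho(H^\mu_y)\le\omega\xi+c(\xi)$, and is therefore settled at $\mu$. The tests at $x$ involve only the fibers at these points. Hence $G^\nu_x=G^\mu_x\cap H^\nu_x$ for $\nu\ge\mu$. By induction, $G^\mu_x\subset H^\nu_x$ for all $\nu$. Taking closures, we see that $x$ is settled at $\mu+1$.
\end{proof}

\begin{lemma}\label{lem.stable}
Let $\lambda$ be as in Theorem \ref{thm.main}. If $H^\lambda$ has no empty fiber, then it is stable.
\end{lemma}

\begin{proof}
Define $\mu(0):=0$ and $\mu(\xi+1):=\mu(\xi)+2c(\xi)+3$, and take suprema at limit ordinals. Then
\begin{equation}\label{eq.S}
\mathrm{S}(\mu(\xi),\omega\xi)\text{ holds for every }\xi.
\end{equation}
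Indeed, this is vacuous for $\xi=0$ and immediate at limit ordinals. To pass from $\xi$ to $\xi+1$, apply Lemma \ref{lem.two} $c(\xi)+1$ times and then Lemma \ref{lem.one}. Induction also gives $\mu(\xi)<\xi+\omega$.

Suppose $n=1$. Then $\mu(D)=3D$. By \eqref{eq.S}, each point is either settled at $3D$ or has at most one element in its fiber at that stage. Since $H^{3D+1}$ has no empty fiber, $H^{3D+1}=H^{3D}$, and this bundle is stable.

Suppose $n\ge2$, so that $\lambda$ is a limit ordinal. Fix $m$. If $\pi_mI\ne0$, then $\init(I)$ contains a monomial of degree $m$, so $\rho(I)\le\rho(\ring z_1^m\e_1)$. The last rank is less than $\omega\xi_m$ for some $\xi_m<\lambda$. Put $\mu_m:=\mu(\xi_m)<\lambda$. By \eqref{eq.S}, for each $y\in E$, either $y$ is settled at $\mu_m$, or $\pi_mH^{\mu_m}_y$ is a single point. In both cases
\begin{equation*}
\pi_mH^{\mu_m}_y=\pi_mH^\lambda_y,
\end{equation*}
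because $H^\lambda_y\ne\void$. Every $P\in(H^\lambda_x)^\circ$ is $H^{\mu_m}$-admissible if $x$ is settled at $\mu_m$, by Lemma \ref{lem.conv}(C). Otherwise $\pi_mH^{\mu_m}_x$ is a single point, so $\pi_mP=\pi_mQ$ for any $Q$ in the nonempty set $G^{\mu_m}_x$. The test of order $m$ involves only the truncations $\pi_m$. Hence in both cases $P$ passes the test of order $m$ for $H^\lambda$. Since $m$ is arbitrary and $(H^\lambda_x)^\circ$ is dense in $H^\lambda_x$, the bundle $H^\lambda$ is stable.
\end{proof}

\section{Smooth sections of a stable bundle}

In the next three lemmas, $H$ is a stable bundle with no empty fiber. Let $\Gamma_m(y)$ be the closure of $\pi_mH_y$ for $y\in E$, and let $\Gamma_m(y):=\pi_m\F$ for $y\notin E$. An \underline{$m$-section} on an open set $U$ is a $C^m$ map $F:U\to\R^D$ with $\jet^m_yF\in\Gamma_m(y)$ for all $y\in U$. We write $\Sec_m$ for the set of $m$-sections on $\Rn$. Clearly $\Sec_{m+1}\subset\Sec_m$.

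By Lemma \ref{lem.conv}(B) and continuity, $m$-sections can be patched. That is, if $(\theta_i)$ is a locally finite, nonnegative, smooth partition of unity, and $F_i$ is an $m$-section near the support of $\theta_i$, then $\sum_i\theta_iF_i$ is an $m$-section.

\begin{lemma}\label{lem.Cm}
For every $m\ge0$ and $x\in\Rn$, the set $\set{\jet^m_xF:F\in\Sec_m}$ is a dense convex subset of $\Gamma_m(x)$.
\end{lemma}

\begin{proof}
Let $x\in E$, and let $P$ be admissible at $x$. Such $P$ are dense in $H_x$, since $H$ is stable. Take $\delta\le1$ from the test of order $m+1$, with $\eps=1$ and all $k\le k^\sharp$. Let $Q\subset B(x,\delta)$ be a small closed cube centered at $x$.

Let $S\subset E\cap Q$ be a finite set containing $x$. Put $\Gamma(x):=\set{\pi_mP}$, and $\Gamma(y):=\Gamma_m(y)$ for $y\ne x$. By Lemma \ref{lem.conv}(B) and Remark \ref{rem.test}(b), the hypotheses of Lemma \ref{lem.FP} hold with $x_0=x$ and with $M$ independent of $S$. We obtain maps $F_S$ with $\jet^m_yF_S\in\Gamma(y)$ for $y\in S$, and these maps are bounded in $C^{m+1}(Q)$ independently of $S$.

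By the Arzel\`a--Ascoli theorem, the $F_S$ lie in a compact subset of $C^m(Q)$. Each condition $\jet^m_yF\in\Gamma(y)$ is closed in $C^m(Q)$. By the finite intersection property, a single $F\in C^m(Q)$ satisfies these conditions for all $y\in E\cap Q$. Thus $F$ is an $m$-section near $x$ with $\jet^m_xF=\pi_mP$.

Near a point outside $E$, every polynomial is an $m$-section. We now patch these local sections, using a partition of unity with one member equal to $1$ near the given point $x$.
\end{proof}

The next lemma is the convex version of the spectral theorem. Its proof adapts the argument for ideals in \cite{W48} and \cite[Chapter II]{Mal66}.

\begin{lemma}\label{lem.dense}
Let $F\in\Sec_m$, let $L\subset\Rn$ be a closed ball, and let $\eps>0$. Then there exists $\tilde F\in\Sec_{m+1}$ with $\norm{F-\tilde F}_{C^m(L)}<\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.Cm}, the convex set $\set{\jet^m_yG:G\in\Sec_{m+1}}$ is dense in $\Gamma_m(y)$. Hence it contains the relative interior of $\Gamma_m(y)$. Sections whose jets are affinely independent at one point have affinely independent jets nearby. So $d(y):=\dim\Gamma_m(y)$ is lower semicontinuous, and the sets $L_p:=\set{y\in L:d(y)\le p}$ are compact.

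Put $F_{-1}:=F$ and $U_{-1}:=\void$. For $p=0,1,\dots,\dim\pi_m\F$, we construct $F_p\in\Sec_m$, as close as we like to $F_{p-1}$ in $C^m(L)$, such that $F_p$ is an $(m+1)$-section on an open set $U_p\supset L_p$. The last $F_p$ is then an $(m+1)$-section near $L$. Patching it outside $L$ with an element of $\Sec_{m+1}$ gives $\tilde F$.

Suppose $F_{p-1}$ and $U_{p-1}$ are given. The set $Z:=L_p\setminus U_{p-1}$ is compact, and $d=p$ on $Z$. We may assume that $Z\ne\void$.

We first move the jets into the relative interior. Near each point of $Z$, some $p+1$ elements of $\Sec_{m+1}$ have affinely independent $m$-jets. Cover $Z$ by finitely many such neighborhoods, and let $G\in\Sec_{m+1}$ be the average of all the sections used. Then $\jet^m_yG$ lies in the relative interior of $\Gamma_m(y)$ for every $y\in Z$. The same is therefore true of
\begin{equation*}
F':=(1-\eta)F_{p-1}+\eta G,
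\end{equation*}
where $\eta>0$ is small. Note that $F'\in\Sec_m$, and that $F'$ is an $(m+1)$-section on $U_{p-1}$.

For $y\in Z$, choose $p+1$ elements of $\Sec_{m+1}$ whose $m$-jets at $y$ are the vertices of a $p$-simplex with $\jet^m_yF'$ in its relative interior. At nearby points $y'\in Z$, their jets still span the affine hull of $\Gamma_m(y')$, because $d(y')=p$. The barycentric coordinates of $\jet^m_{y'}F'$ remain positive there. By compactness, we obtain a finite set $\mathcal G\subset\Sec_{m+1}$ with the following property. For each $y\in Z$, there is $G_y$ in the convex hull of $\mathcal G$ with $\jet^m_yG_y=\jet^m_yF'$.

Since $\mathcal G$ is finite, Taylor's theorem gives, uniformly in $y\in Z$ as $\delta\to0$,
\begin{equation}\label{eq.small}
\abs{\partial^\alpha(G_y-F')}=o(\delta^{m-\abs{\alpha}})\quad\text{on }B(y,3\sqrt n\,\delta),\quad\text{for }\abs{\alpha}\le m.
\end{equation}
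Tile $\Rn$ by cubes $Q$ of sidelength $\delta$. Let $(\theta_Q)$ be a nonnegative smooth partition of unity, with $\theta_Q$ supported in the concentric double $2Q$ and $\abs{\partial^\alpha\theta_Q}\le C\delta^{-\abs{\alpha}}$ for $\abs{\alpha}\le m$. Whenever $2Q$ meets $Z$, pick $y_Q\in2Q\cap Z$. Summing over these cubes, set
\begin{equation*}
F_p:=F'+\sum_Q\theta_Q\,(G_{y_Q}-F').
\end{equation*}
This is a patching of $F'$ and the $G_{y_Q}$. So $F_p\in\Sec_m$, and $F_p$ is an $(m+1)$-section on $U_{p-1}$. It is also an $(m+1)$-section near $Z$, where the coefficient of $F'$ vanishes. Finally, \eqref{eq.small} and the bounded overlap of the cubes $2Q$ show that $\norm{F_p-F'}_{C^m(L)}\to0$ as $\delta\to0$. This completes the induction.
\end{proof}

\begin{lemma}\label{lem.smooth}
Let $x\in E$. The series $\jet_xF$, where $F\in C^\infty(\Rn,\R^D)$ satisfies $\jet_yF\in H_y$ for all $y\in E$, form a dense subset of $H_x$. In particular, such an $F$ exists.
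\end{lemma}

\begin{proof}
Fix $P\in H_x$, $\ell\ge1$, and $\eps>0$. By Lemma \ref{lem.Cm}, there is $F_\ell\in\Sec_\ell$ whose $\ell$-jet at $x$ is within $\eps$ of $\pi_\ell P$. By Lemma \ref{lem.dense}, we can choose successively $F_{m+1}\in\Sec_{m+1}$, for $m\ge\ell$, with
\begin{equation*}
\norm{F_{m+1}-F_m}_{C^m(\overline{B(x,m)})}<2^{-m}\eps.
\end{equation*}
For each $k$, the sequence $(F_m)_{m\ge\max\{k,\ell\}}$ converges in $C^k$ on compact sets. Its limit $F$ is therefore $C^\infty$, and $\pi_k\jet_yF\in\Gamma_k(y)$ for all $k$ and $y$. Since $H_y$ is closed, $\jet_yF\in H_y$ for $y\in E$. Moreover, $\pi_\ell\jet_xF$ is within $C\eps$ of $\pi_\ell P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By \eqref{eq.nec}, the Taylor series of any solution lie in $H^\lambda$. Conversely, suppose that $H^\lambda$ has no empty fiber. It is stable by Lemma \ref{lem.stable}. The maps produced by Lemma \ref{lem.smooth} are solutions, because $H^\lambda_y\subset H^0_y$. This proves (A) and the first assertion of (B).

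If each $K(x)$ is affine, the solutions form a coset of a $C^\infty(\Rn)$-module. By Borel's lemma, their Taylor series at $x$ form a coset of a submodule of $\F$. This coset is closed by \eqref{eq.krull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.count}]
For a closed set $S\subset E$, let $H^\mu(S)$ denote the bundles of the problem restricted to $S$. Their fibers shrink as $S$ grows. By Theorem \ref{thm.main}, it suffices to prove the following for each countable ordinal $\mu$ and each $x\in E$:
\begin{equation}\label{eq.witness}
H^\mu_x(S)=H^\mu_x\quad\text{for some countable compact }S\subset E\text{ containing }x.
\end{equation}
Since the refinement is local, such an $S$ can be taken inside any prescribed ball about $x$.

For $\mu=0$, take $S=\set{x}$. If $\mu$ is the limit of an increasing sequence $\mu_j$, take the union of sets $S_j\subset B(x,1/j)$ that serve for $\mu_j$. It remains to pass from $\mu$ to $\mu+1$.

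Call $Y\subset E\setminus\set{x}$ \underline{thin} if only finitely many of its points lie outside each ball about $x$. Let $G(Y)$ be the set of $P\in H^\mu_x$ that pass all the tests for $H^\mu$ when the points $x_1,\dots,x_k$ are restricted to $Y$. It is $\ring$-convex by Lemma \ref{lem.bundle}. A failed test fails along a sequence of $k$-tuples tending to $x$, so
\begin{equation*}
G^\mu_x=\bigcap_{Y\text{ thin}}G(Y).
\end{equation*}

The space $\F$ is second countable. Hence the intersection of all the closures $\overline{G(Y)}$ equals the intersection of countably many of them, say those for $Y_1,Y_2,\dots$. The set $Y_0:=\bigcup_j(Y_j\cap B(x,1/j))$ is thin, and $G(Y_0)\subset G(Y_j)$ for all $j$. Thus $A:=\overline{G(Y_0)}$ is the smallest of the closures, and $\overline{G(Y\cup Y_0)}=A$ for every thin $Y$. If $A\ne\void$, Lemma \ref{lem.conv}(C) gives $A^\circ\subset G(Y\cup Y_0)\subset G(Y)$ for every thin $Y$, so $A^\circ\subset G^\mu_x$. Whether or not $A$ is empty, we conclude that $A=H^{\mu+1}_x$.

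For $y\in Y_0\cup\set{x}$, let $S_y$ satisfy \eqref{eq.witness} for $\mu$ and $y$, with $S_y\subset B(y,\abs{y-x})$ if $y\ne x$. The union $S$ of these sets is countable and compact. We have $H^\mu_y(S)=H^\mu_y$ for $y\in Y_0\cup\set{x}$. Therefore $H^{\mu+1}_x\subset H^{\mu+1}_x(S)\subset A=H^{\mu+1}_x$, as required.
\end{proof}

\section{Sharpness of the number of refinements}

In this section $n\ge2$, $\lambda=\omega^{n-1}\cdot D$, and $1\le\mu<\lambda$. As in Paw{\l}ucki's example \cite{P98}, we use small arcs that have higher and higher contact with a line. We attach them along a countable compact subset of the line. Each Cantor--Bendixson derivative of this set forces one more transversal Taylor coefficient of a solution to vanish, while each refinement detects at most one more.

Write points of $\Rn$ as $(t,y)\in\R\times\R^{n-1}$. Order the pairs $(i,\beta)\in\set{1,\dots,D}\times\N^{n-1}$ lexicographically. This order has type $\lambda$, so we identify each pair with an ordinal $\gamma<\lambda$. We write $e_\gamma:=y^\beta\e_i$; in particular, $e_0=\e_1$. With $z=(s,y)$, every $P\in\F$ has the form $P=\sum_\gamma a_\gamma(s)e_\gamma$. Define
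\begin{equation*}
M_\gamma:=\set{P\in\F:a_{\gamma'}=0\text{ for all }\gamma'<\gamma}.
\end{equation*}

For an integer $N\ge2$ and $\gamma=(i,\beta)$, put
\begin{equation*}
w_N(\gamma):=(i-1)N^n+\sum_{j=1}^{n-1}\beta_jN^{n-j}.
\end{equation*}
We say that $N$ is \underline{large for $\gamma$} if $N>\max_j\beta_j$. Comparing digits in base $N$, we see that
\begin{equation}\label{eq.gap}
w_N(\gamma')\ge w_N(\gamma)+N\quad\text{if $\gamma'>\gamma$ and $N$ is large for $\gamma$.}
\end{equation}

Let $X\subset\R$ be a compact well-ordered set with largest element $v$. We identify $u\in X$ with $(u,0)\in\Rn$, and write $r(u)$ for the Cantor--Bendixson rank of $u$ in $X$. For each $u\in X$, choose $0<\eps_u\le1/4$ with $(u,u+2\eps_u]\cap X=\void$. Choose also distinct integers $N_u\ge2$, and write $w_u:=w_{N_u}$. With $N=N_u$, define
\begin{equation*}
\varphi_u(s):=\big(u+s,\,s^{N^{n-1}},\dots,s^{N^2},s^N\big),\qquad R_uF(s):=\sum_{i=1}^Ds^{(i-1)N^n}F_i(\varphi_u(s)).
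\end{equation*}
On Taylor series at $u$, this operation takes the form $R_uP=\sum_\gamma a_\gamma(s)s^{w_u(\gamma)}$.

Let $E$ be the union of the disjoint arcs $\varphi_u([0,\eps_u])$. It is compact. Put $b_v(s):=s^{w_v(\mu)}$, and $b_u:=0$ for $u\ne v$. We impose the constraints
\begin{equation}\label{eq.constraints}
R_uF(s)=b_u(s)\quad\text{for }u\in X,\ 0\le s\le\eps_u.
\end{equation}
This is an instance of Problem \ref{prob.main} in which each $K(x)$ is a hyperplane. For $D=1$, it is Whitney's problem for a continuous function $f:E\to\R$. Near $\varphi_u(s)$ with $s>0$, the map $b_u(t-u)\e_1$ is a solution. So by \eqref{eq.nec}, only the fibers over $X$ can ever be empty.

\begin{lemma}\label{lem.obstruct}
Let $\sigma<\lambda$. Suppose that $r(v)=\sigma+1$ and $N_v$ is large for $\sigma$. For $u\ne v$, suppose that $r(u)\le\sigma$ and $N_u$ is large for $r(u)$. If $F\in C^\infty(\Rn,\R^D)$ satisfies \eqref{eq.constraints} for all $u\ne v$, then $R_vF(s)=O(s^{w_v(\sigma)+1})$.
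\end{lemma}

\begin{proof}
For $\gamma=(i,\beta)$, let $A_\gamma(t):=\partial_y^\beta F_i(t,0)/\beta!$. We show by induction on $r(u)$ that $A_{r(u)}(u)=0$ for $u\ne v$.

For each $\gamma<r(u)$, the point $u$ is a limit of points of rank $\gamma$, and $A_\gamma$ vanishes at these. By Rolle's theorem, all derivatives of $A_\gamma$ vanish at $u$. Hence $\jet_uF\in M_{r(u)}$. By \eqref{eq.gap}, the coefficient of $s^{w_u(r(u))}$ in $R_u\jet_uF$ is $A_{r(u)}(u)$. It vanishes by \eqref{eq.constraints}, which completes the induction.

The same argument at $v$ gives $\jet_vF\in M_{\sigma+1}$. The conclusion follows from \eqref{eq.gap}.
\end{proof}

For $u\in X$ and $\gamma<\lambda$, let
\begin{equation*}
L_\gamma(u):=\set{P\in M_\gamma:R_uP=b_u}.
\end{equation*}
These sets decrease with $\gamma$, and $L_0(u)\subset H^0_u$. Moreover,
\begin{equation}\label{eq.nonempty}
e_\mu\in L_\mu(v),\qquad 0\in L_\gamma(u)\quad\text{for }u\ne v\text{ and all }\gamma.
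\end{equation}

\begin{lemma}\label{lem.survive}
Let $u\in X$, $P\in L_\gamma(u)$, and $m\ge0$. Unless $u$ is isolated in $X$, suppose we are also given $\gamma'<\gamma$. Then there is a $C^m$ map $G$ with $\jet^m_uG=\pi_mP$ such that the following hold for every $x\ne u$ near $u$.
\begin{enumerate}[(A)]
\item If $x\in X$, then $\jet^m_xG\in\pi_mL_{\gamma'}(x)$.
\item If $x\notin X$, then $\jet^m_xG$ is the $m$-jet of a $C^\infty$ solution of \eqref{eq.constraints} near $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(t,y):=(\pi_mP)(t-u,y)$. This is a finite sum $\sum_{\tau\ge\gamma}A_\tau(t)e_\tau$ with polynomial coefficients $A_\tau$. Since $R_uP=b_u$, we have $R_uF-b_u=O(s^{m+1})$.

Let $X_0$ consist of the points of $X\setminus\set{u}$ in a small neighborhood of $u$. If $u$ is isolated, we take $X_0$ to be empty. Each $x\in X_0$ lies to the left of $u$, so $b_x=0$. The integers $N_x$ are distinct. So we may assume that for each $x\in X_0$, $N_x$ exceeds $m$ and is large for $\gamma'$. By \eqref{eq.gap},
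\begin{equation}\label{eq.residual}
R_xF(s)=\sum_\tau A_\tau(x+s)s^{w_x(\tau)},\qquad w_x(\gamma')+N_x\le w_x(\tau)\le CN_x^n,
\end{equation}
where $C$ does not depend on $x\in X_0$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$. For $x\in X_0\cup\set{u}$, define
\begin{equation*}
g_x(x+s):=\begin{cases}\chi(s/\eps_x)\,(R_xF-b_x)(s)&\text{if }s>0,\\0&\text{if }s\le0.\end{cases}
\end{equation*}
Each $g_x$ is $C^m$, is smooth away from $x$, and has zero $m$-jet at every point of $X$. By \eqref{eq.residual}, for $x\in X_0$,
\begin{equation*}
\norm{g_x}_{C^m(\R)}\le CN_x^{nm}(2\eps_x)^{N_x-m}\le CN_x^{nm}2^{m-N_x}.
\end{equation*}
These bounds are summable. Hence
\begin{equation*}
G(t,y):=F(t,y)-\sum_{x\in X_0\cup\set{u}}g_x(t)\e_1
\end{equation*}
is $C^m$, and it has the same $m$-jet as $F$ at every point of $X$.

By construction, $G$ satisfies \eqref{eq.constraints} near $u$, and it is smooth near each point of $E\setminus X$. Near a point outside $E$, every polynomial is a solution. This proves (B).

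For $x\in X_0$, consider the series $\jet_xF-s^{-w_x(\gamma')}R_xF(s)\,e_{\gamma'}$. It belongs to $L_{\gamma'}(x)$. By \eqref{eq.residual} and the inequality $N_x>m$, its truncation to degree $m$ is $\jet^m_xF=\jet^m_xG$. This proves (A).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
We prove (A) first; it suffices to treat $\mu\ge1$. We claim that
\begin{equation}\label{eq.LH}
L_\gamma(u)\subset H^\gamma_u\quad\text{for all }u\in X,\ \gamma<\lambda.
\end{equation}
This holds for $\gamma=0$, and it passes to limit ordinals. To pass from $\gamma$ to $\gamma+1$, let $P\in L_{\gamma+1}(u)\subset H^\gamma_u$ and apply Lemma \ref{lem.survive} with $\gamma'=\gamma$. By the induction hypothesis and \eqref{eq.nec}, the $m$-jets of $G$ at the points of $E$ near $u$ lie in $\pi_mH^\gamma$. By Remark \ref{rem.test}(c), $P$ is $H^\gamma$-admissible. This proves \eqref{eq.LH}.

By \eqref{eq.nonempty} and \eqref{eq.LH}, $H^\mu$ has no empty fiber. Now let $\sigma:=\mu$, take $X$ of order type $\omega^{\sigma+1}+1$, and choose the $N_u$ as in Lemma \ref{lem.obstruct}. That lemma shows that \eqref{eq.constraints} has no solution.

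For the nonnegative problem, let $D=1$ and use the data $f^2$ on $E$. Let $\tilde H^\gamma$ be the corresponding bundles over $\Rn$. The square of a local solution of \eqref{eq.constraints} is a local solution of this problem. So the proof of \eqref{eq.LH}, with $G^2$ in place of $G$, shows that $P^2\in\tilde H^\gamma_u$ for all $P\in L_\gamma(u)$. Thus $\tilde H^\mu$ has no empty fiber. This time define $\sigma$ by $e_\sigma=e_\mu^2$, and choose $X$ and the $N_u$ accordingly. On the arc at $v$ we have $f^2=s^{w_v(\sigma)}$. By Lemma \ref{lem.obstruct}, $f^2$ has no $C^\infty$ extension. This proves (A).

\medskip
We turn to (B). Let $\mathcal P_k$ be the family of sets $A\subset\N^k$ such that
\begin{equation*}
\exists^\infty i_1\ \cdots\ \exists^\infty i_k:\ (i_1,\dots,i_k)\in A,
\end{equation*}
where $\exists^\infty$ means ``there are infinitely many''. We regard $\mathcal P_k$ as a subset of the Cantor space $2^{\N^k}$.

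Every $\mathbf{\Sigma}^0_k$ or $\mathbf{\Pi}^0_k$ subset of the Cantor space is a continuous preimage of $\mathcal P_k$. This follows by induction on $k$. Indeed, such a set is the limit of a monotone sequence of sets of the preceding classes (clopen sets, if $k=1$), and a point belongs to the limit exactly when it belongs to infinitely many terms. The Borel hierarchy does not collapse. So it suffices to show that, for each $k\ge2$, the complement of $\mathcal P_k$ is a continuous preimage of the family of compact sets in (B).

Let $D=1$ and $\mu=k-1$. Take $X$ order isomorphic to the ordinal interval $[1,\omega^k]$, and take all $N_u>k$. The isolated points of $X$ correspond to the ordinals
\begin{equation*}
\omega^{k-1}i_1+\dots+\omega\, i_{k-1}+i_k+1,\qquad(i_1,\dots,i_k)\in\N^k.
\end{equation*}
For $A\subset\N^k$, let $X_A$ be obtained from $X$ by deleting the isolated points whose index is not in $A$. Carry out the construction above for $X_A$, with the same $\eps_u$ and $N_u$, and let $f_A$ be the resulting function.

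For each $\eta>0$, all but finitely many of the arcs at isolated points of $X$ lie within distance $\eta$ of the derived set of $X$. The function $f_A$ vanishes on the derived set and on those of these arcs that remain. Hence the graph of $f_A$ depends continuously on $A$.

Let $r_A$ denote rank in $X_A$. A point of rank $j\ge1$ in $X$ keeps its rank in $X_A$ exactly when infinitely many of the points of rank $j-1$ converging to it remain and keep their rank. Thus $r_A(v)=k$ if and only if $A\in\mathcal P_k$. In that case $f_A$ has no $C^\infty$ extension, by Lemma \ref{lem.obstruct} with $\sigma=k-1$.

Suppose instead that $r_A(v)\le k-1$. All other points of $X_A$ near a point $u\in X_A$ have rank less than $r_A(u)$. Apply Lemma \ref{lem.survive} with $\gamma=r_A(u)$, and with $\gamma'=\gamma-1$ if $\gamma>0$. By induction on $\nu$, we obtain $L_{r_A(u)}(u)\subset H^\nu_u$ for all $u\in X_A$ and all $\nu$. These sets are nonempty by \eqref{eq.nonempty}. By Theorem \ref{thm.main}, $f_A$ has a $C^\infty$ extension.

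Thus $f_A$ extends exactly when $A\notin\mathcal P_k$, and (B) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP04} M.~Aschenbrenner and W.~Y. Pong. Orderings of monomial ideals. \emph{Fund. Math.} 181 (2004), 27--74.

\bibitem{BM98} E.~Bierstone and P.~D. Milman. Geometric and differential properties of subanalytic sets. \emph{Ann. of Math.} 147 (1998), 731--785.

\bibitem{BMP03} E.~Bierstone, P.~D. Milman, and W.~Paw{\l}ucki. Differentiable functions defined in closed sets. A problem of Whitney. \emph{Invent. Math.} 151 (2003), 329--352.

\bibitem{BH98} W.~Bruns and J.~Herzog. \emph{Cohen--Macaulay Rings}, revised edition. Cambridge University Press, 1998.

\bibitem{F06} C.~Fefferman. Whitney's extension problem for $C^m$. \emph{Ann. of Math.} 164 (2006), 313--359.

\bibitem{FI20} C.~Fefferman and A.~Israel. \emph{Fitting Smooth Functions to Data}. CBMS Regional Conference Series in Mathematics 135, American Mathematical Society, 2020.

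\bibitem{FIL16} C.~Fefferman, A.~Israel, and G.~K. Luli. Finiteness principles for smooth selection. \emph{Geom. Funct. Anal.} 26 (2016), 422--477.

\bibitem{FIL17} C.~Fefferman, A.~Israel, and G.~K. Luli. Interpolation of data by smooth nonnegative functions. \emph{Rev. Mat. Iberoam.} 33 (2017), 305--324.

\bibitem{FJL} C.~Fefferman, F.~Jiang, and G.~K. Luli. $C^2$ interpolation with range restriction. \emph{Rev. Mat. Iberoam.} 39 (2023). arXiv:2107.08272.

\bibitem{FL14} C.~Fefferman and G.~K. Luli. The Brenner--Hochster--Koll\'ar and Whitney problems for vector-valued functions and jets. \emph{Rev. Mat. Iberoam.} 30 (2014), 875--892.

\bibitem{G58} G.~Glaeser. \'Etude de quelques alg\`ebres tayloriennes. \emph{J. Analyse Math.} 6 (1958), 1--124.

\bibitem{JL20} F.~Jiang and G.~K. Luli. $C^2(\R^2)$ nonnegative extension by bounded-depth operators. \emph{Adv. Math.} 375 (2020), 107391.

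\bibitem{JLO-sf} F.~Jiang, G.~K. Luli, and K.~O'Neill. On the shape fields finiteness principle. \emph{Int. Math. Res. Not.} (2022). arXiv:2010.09827.

\bibitem{JLO-inf} F.~Jiang, G.~K. Luli, and K.~O'Neill. Smooth selection for infinite sets. \emph{Adv. Math.} 407 (2022), 108566.

\bibitem{Mac01} D.~Maclagan. Antichains of monomial ideals are finite. \emph{Proc. Amer. Math. Soc.} 129 (2001), 1609--1615.

\bibitem{Mal66} B.~Malgrange. \emph{Ideals of Differentiable Functions}. Oxford University Press, 1966.

\bibitem{Mer66} J.~Merrien. Prolongateurs de fonctions diff\'erentiables d'une variable r\'eelle. \emph{J. Math. Pures Appl.} 45 (1966), 291--309.

\bibitem{P98} W.~Paw{\l}ucki. Examples of functions $C^k$-extendable for each $k$ finite, but not $C^\infty$-extendable. \emph{Banach Center Publ.} 44 (1998), 183--187.

\bibitem{S75} W.~Y. Sit. Well-ordering of certain numerical polynomials. \emph{Trans. Amer. Math. Soc.} 212 (1975), 37--45.

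\bibitem{W34} H.~Whitney. Differentiable functions defined in closed sets. I. \emph{Trans. Amer. Math. Soc.} 36 (1934), 369--387.

\bibitem{W48} H.~Whitney. On ideals of differentiable functions. \emph{Amer. J. Math.} 70 (1948), 635--658.

\end{thebibliography}

\end{document}
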